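\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\SC}{\mathrm{sc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\DKL}{D_{\mathrm{KL}}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Large deviations for the spectrum of Wigner matrices\\ with arbitrary tails}
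\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Hermitian random matrices with a negligible diagonal and iid entries above it, whose law may depend arbitrarily on the dimension $n$. For real entries, and more generally for laws invariant under conjugation, we prove that the empirical spectral distribution satisfies a large deviation principle with speed $n$ and a good rate function if and only if it converges. This removes the tail and regularity assumptions from a theorem of Bordenave, Guionnet and Male. A key step is that the limiting spectrum determines the L\'evy measure of the entries. For sparse Wigner matrices with average degree $d$, we also obtain the large deviation principle with speed $nd$ in the whole range $1\ll d\ll n$. It was known for $d\gg\ln n$ and bounded entries.
\end{abstract}

\section{Introduction}

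\subsection{Large deviations for the empirical spectral distribution}

\paragraph{Background}
Let $Y$ be a Hermitian matrix of size $n$ with eigenvalues $\lambda_1,\dots,\lambda_n$. Its \emph{empirical spectral distribution} (ESD) is
$$
L_Y=\frac1n\sum_{k=1}^n\delta_{\lambda_k}\in\cP(\R),
$$
where $\cP(\R)$ carries the weak topology. We are interested in \emph{large deviation principles} (LDP) for $L_Y$ when $Y$ has independent entries. Our terminology is that of \cite{DZ}. In particular, a rate function is \emph{good} if its level sets are compact.

The speed of such an LDP depends on the entries. It is $n^2$ for the Gaussian ensembles \cite{BAG97}, and $n^{1+\alpha/2}$ for Wigner matrices whose tails decay like $e^{-ct^\alpha}$ with $\alpha<2$ \cite{BC14}. Augeri \cite{Aug} obtained the speed $nd$ for sparse Wigner matrices with bounded entries and average degree $d$, when $\ln n\ll d\ll n$. Building on \cite{BC15}, Bordenave, Guionnet and Male \cite{BGM} obtained the speed $n$ when $d$ is fixed, and for a class of heavy-tailed matrices. Their Theorem 1.3 makes three assumptions on the law $\gamma_n$ of the entries. It is invariant under conjugation. The measures $n\gamma_n$ converge, on every Borel set avoiding the origin, to a non-zero Radon measure which is finite at infinity. Finally, for some $\alpha<2$,
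\begin{equation}\label{eq:tail}
n\,\P(|Y_{ij}|\ge t)\le c_0t^{-\alpha}\qquad\text{for all }0<t\le1\text{ and all }i,j.
\end{equation}

Our first aim is to find exactly when an LDP with speed $n$ holds. Our second aim is to treat the average degrees which lie between those of \cite{BGM} and \cite{Aug}.

\paragraph{Wigner matrices with arbitrary entries}
Let $Y=Y_n$ be Hermitian, with $(Y_{ij})_{i<j}$ iid of law $\gamma_n\in\cP(\C)$. We assume throughout that the diagonal entries are independent and that
\begin{equation}\label{eq:diag}
\frac1n\sum_{i=1}^n\E[1\wedge Y_{ii}^2]\to0.
\end{equation}
Set $m_n=\E[Y_{12}\one_{|Y_{12}|\le1}]$.

\begin{theorem}\label{th:main}
Assume that $Y_{12}\to0$ in probability. The following are equivalent:
\begin{itemize}
\item[(i)] $\sum_{j=2}^n|Y_{1j}-m_n|^2$ converges in law to a finite random variable;
\item[(ii)] $L_Y$ converges in probability to a deterministic element of $\cP(\R)$;
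\item[(iii)] $L_Y$ satisfies an LDP in $\cP(\R)$ with speed $n$ and a good rate function.
\end{itemize}
In this case the rate function depends only on the limit law in (i), and it has a unique minimizer.
\end{theorem}

In the symmetry class of \cite{BGM}, and in particular for real entries, no assumption on the size of the off-diagonal entries is needed.

\begin{corollary}\label{cor:main}
For an arbitrary sequence of laws $\gamma_n$ invariant under conjugation, (ii) and (iii) are equivalent.
\end{corollary}

Some condition like \eqref{eq:diag} is necessary. If one alternates between a Wigner matrix and a diagonal matrix with iid semicircular entries, then the ESD converges but satisfies no LDP with speed $n$.

By the classical theory of null arrays \cite[Chapter 15]{Kal}, the limit in (i) has Laplace transform $e^{-\psi}$, where
\begin{equation}\label{eq:psi}
\psi(s)=\sigma^2s+\int(1-e^{-sx^2})\,\Lambda(dx),
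\end{equation}
$\sigma\ge0$, and $\Lambda$ is a measure on $(0,\infty)$ with $\int(1\wedge x^2)d\Lambda<\infty$. We call $(\sigma,\Lambda)$ the \emph{characteristics} of $Y$. Condition (i) is equivalent to the weak convergence of finite measures on $[0,\infty)$
\begin{equation}\label{eq:theta}
\theta_n(dx):=(1\wedge x^2)\,n\P(|Y_{12}-m_n|\in dx)\ \longrightarrow\ \theta(dx):=\sigma^2\delta_0(dx)+(1\wedge x^2)\Lambda(dx).
\end{equation}
We denote the rate function by $J_{\sigma,\Lambda}$ and its minimizer by $\mu_{\sigma,\Lambda}$.

The bound \eqref{eq:tail} gives $n|m_n|^2\to0$, and the assumptions of \cite[Theorem 1.3]{BGM} then imply (i) with $\sigma=0$. Theorem \ref{th:main} also covers several cases which they exclude:
\begin{itemize}
\item a Gaussian component $\sigma>0$, as in the sum of a Wigner matrix and a sparse or L\'evy matrix;
\item intensities such as $x^{-3}(\ln x)^{-2}dx$ near $0$;
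\item L\'evy matrices built from integer-valued variables, for which setwise convergence fails;
\item complex entries without any symmetry.
\end{itemize}

The ensembles defined by (i), without centering, were introduced by Jung \cite{Jung}, who studied the convergence of their ESD. For L\'evy matrices this convergence is due to \cite{BAG08}, see also \cite{BCC}. Necessary and sufficient conditions for convergence to the semicircle law are given in \cite{Chin}. The implication (ii)$\Rightarrow$(i) rests on the following uniqueness theorem, which involves no moment assumption.

\begin{theorem}\label{th:inj}
The map $(\sigma,\Lambda)\mapsto\mu_{\sigma,\Lambda}$ is injective.
\end{theorem}

\paragraph{The rate function}
Let $\Lambda$ be a finite measure on $(0,\infty)$ with mass $d$. Let $B^\Lambda$ be the symmetric matrix with zero diagonal and iid entries of law $(1-d/n)\delta_0+\Lambda/n$ above it. By \cite[Theorem 1.1]{BGM}, $L_{B^\Lambda}$ satisfies an LDP with speed $n$ and a good rate function $J_\Lambda$. Its value at $p$ is the least entropy of a unimodular weighted tree with mean spectral measure $p$. Its minimizer is the mean spectral measure at the root of the Galton--Watson tree in which the weights from a vertex to its children form a Poisson process of intensity $\Lambda$. This is the only result of \cite{BGM} that our proofs use.

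For a general $\Lambda$, let $\Lambda_\eps$ be its restriction to $(\eps,\infty)$. Let $\SC_s$ be the semicircle law of variance $s$, and let $\boxplus$ denote free convolution.

\begin{theorem}\label{th:rate}
Every pair $(\sigma,\Lambda)$ as in \eqref{eq:psi} occurs, and the following holds.
\begin{itemize}
\item[(a)] Along any sequence $\eps\to0$ avoiding the atoms of $\Lambda$, and with $O$ ranging over the neighborhoods of $p$,
$$J_{0,\Lambda}(p)=\sup_{O}\,\liminf_{\eps\to0}\,\inf_{O}J_{\Lambda_\eps}.$$
\item[(b)] $J_{\sigma,\Lambda}(q\boxplus\SC_{\sigma^2})=J_{0,\Lambda}(q)$ for all $q\in\cP(\R)$, and $J_{\sigma,\Lambda}=\infty$ at measures not of this form.
\item[(c)] $J_{\sigma,\Lambda}$ is finite at more than one point if and only if $\Lambda\ne0$.
\end{itemize}
\end{theorem}

Thus $n$ is the true speed exactly when the limit is not a (possibly degenerate) semicircle law. The mechanism behind (b), in which the small entries act by free convolution, was discovered by Bordenave and Caputo \cite{BC14} at a different speed.

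\paragraph{Weighted graphs with diverging average degree}
We now turn to a family with $\Lambda=0$. Let $(A_{ij})_{i<j}$ be iid Bernoulli variables with mean $d/n$, and let $(X_{ij})_{i<j}$ be iid with law $\gamma\in\cP(\C)$, independent of $A$. Let $Y$ be the Hermitian matrix with zero diagonal and
\begin{equation}\label{eq:sparse}
Y_{ij}=A_{ij}X_{ij}/\sqrt d,\qquad i<j.
\end{equation}
For $\lambda\in\R$ and $u\ge0$, set
$$
\ell(\lambda)=\int(e^{\lambda|x|^2}-1)\,\gamma(dx),\qquad \ell^*(u)=\sup_{\lambda\in\R}\{\lambda u-\ell(\lambda)\}.
$$
A \emph{kernel} is a symmetric integrable function $W:[0,1]^2\to[0,\infty)$. Suppose that $\int W(\cdot,y)dy$ is bounded. By \cite[Theorem 2.1]{AEK}, for each $t>0$ the equation
\begin{equation}\label{eq:qve}
\frac1{h_t(x)}=t+\int_0^1W(x,y)h_t(y)\,dy
\end{equation}
has a unique bounded positive solution, and there is a symmetric $\upsilon_W\in\cP(\R)$ such that $\int t(t^2+x^2)^{-1}\upsilon_W(dx)=\int h_t$. Its second moment is $\|W\|_1$. The map $W\mapsto\upsilon_W$ extends to all kernels by continuity in $L^1$, see \cite{Aug} or Lemma \ref{le:kernel}.

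\begin{theorem}\label{th:sparse}
Assume that $d\to\infty$, $d/n\to0$, $\gamma\ne\delta_0$, and that $\ell$ is finite on $\R$. For the matrix \eqref{eq:sparse}, $L_Y$ satisfies an LDP in $\cP(\R)$ with speed $nd$ and good rate function
$$
I_\gamma(p)=\inf\{\cH(W):\upsilon_W=p\},\qquad\text{where }\ \cH(W)=\frac12\iint\ell^*(W).
$$
\end{theorem}

Augeri \cite{Aug} proved this for $d\gg\ln n$, when $\gamma$ is a centered real law with bounded support or $\gamma=\delta_1$. In the remarks following her theorem she expects the rate function to be different for $1\ll d\lesssim\ln n$. Theorem \ref{th:sparse} shows that it is the same. Together with \cite[Theorem 1.1]{BGM}, it gives the LDP for the ESD of Erd\H os--R\'enyi graphs for fixed $d$ and for every $1\ll d\ll n$.

We do not determine the true speed for every ensemble with $\Lambda=0$. In particular we do not treat dense Rademacher matrices, nor \eqref{eq:sparse} with Gaussian $\gamma$, for which \cite{Aug} predicts an additional mechanism.

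\subsection{Organization of the paper}

Section \ref{sec:prelim} gathers perturbation and concentration estimates. Section \ref{sec:ldp} proves (i)$\Rightarrow$(iii) and Theorem \ref{th:rate}. Section \ref{sec:converse} proves Theorem \ref{th:inj} and completes the proofs of Theorem \ref{th:main} and Corollary \ref{cor:main}. Section \ref{sec:sparse} proves Theorem \ref{th:sparse}. Section \ref{sec:analytic} contains a lemma of complex analysis needed for Theorem \ref{th:inj}.

\section{Perturbations of the ESD}\label{sec:prelim}

\subsection{Distance and exponential approximations}

For $p,q\in\cP(\R)$ and $\Im z>0$, set
$$
g_p(z)=\int\frac{p(dx)}{x-z},\qquad\rho(p,q)=\sup_{1\le t\le2}|g_p(\ii t)-g_q(\ii t)|.
$$
The distance $\rho$ metrizes the weak topology. Montel's theorem and the identity theorem give the following property.

\medskip
\noindent(M) \emph{For all $t_0\ge1$ and $\delta>0$, there are a finite set $T\subset[t_0,\infty)$ and $\delta'>0$ such that $\max_{t\in T}|g_p(\ii t)-g_q(\ii t)|\le\delta'$ implies $\rho(p,q)\le\delta$.}
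\medskip

\noindent We write $\tr=\frac1n\Tr$. The interlacing and Hoffman--Wielandt inequalities give
\begin{equation}\label{eq:rank}
\rho(L_A,L_B)\le\frac\pi n\operatorname{rank}(A-B),\qquad\rho(L_A,L_B)^2\le\tr(A-B)^2.
\end{equation}

Non-negative random variables $\xi_{n,\eps}$ are called \emph{negligible} at speed $v_n$ if, for all $\delta>0$,
$$
\lim_{\eps\to0}\limsup_{n\to\infty}\frac1{v_n}\ln\P(\xi_{n,\eps}>\delta)=-\infty.
$$
The parameter $\eps$ may be absent, or replaced by one tending to infinity. The speed is $n$ except in Section \ref{sec:sparse}. We use two standard facts \cite[Theorems 4.2.13, 4.2.16 and Lemma 1.2.18]{DZ}. First, if $\rho(p_n,p_n')$ is negligible, then an LDP with good rate function passes from $p_n$ to $p_n'$. Second, suppose that $p_n$ is exponentially tight, that $\rho(p_n,p_{n,\eps})$ is negligible, and that $p_{n,\eps}$ satisfies an LDP with rate function $J^\eps$. Then $p_n$ satisfies an LDP with good rate function
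\begin{equation}\label{eq:gamma}
p\mapsto\sup_{\delta>0}\,\liminf_{\eps\to0}\,\inf\{J^\eps(q):\rho(p,q)<\delta\}.
\end{equation}

\begin{lemma}\label{le:pert}
Let $A,\Delta$ be Hermitian and set $N(\Delta)=\frac1n\sum_{i,j}1\wedge|\Delta_{ij}|^2$.
\begin{itemize}
\item[(a)] $\rho(L_{A+\Delta},L_A)\le\pi N(\Delta)+\sqrt{N(\Delta)}$.
\item[(b)] If $(\Delta_{ij})_{i\le j}$ are independent and $\lim_\eps\limsup_n\E N(\Delta)=0$, then $N(\Delta)$ is negligible.
\item[(c)] If $\Delta$ has zero diagonal and $\Delta_{ij}=m$ for all $i<j$, then $\rho(L_{A+\Delta},L_A)\le5\sqrt{|m|}+\pi/n$.
\end{itemize}
\end{lemma}

\begin{proof}
The entries of modulus larger than $1$ form a matrix of rank at most $nN(\Delta)$, so (a) follows from \eqref{eq:rank}. For (b), note that $\E e^{\lambda\xi}\le\exp(e^\lambda\E\xi)$ if $0\le\xi\le1$ and $\lambda>0$. Hence
$$\P(N(\Delta)\ge\delta)\le\exp\big(-n\lambda\delta/2+ne^\lambda\E N(\Delta)\big),$$
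and $\lambda$ is arbitrary. For (c), cut $[n]=\{1,\dots,n\}$ into consecutive blocks of length $k=\lceil|m|^{-1/2}\rceil$, the last one possibly shorter. The block diagonal part of $\Delta$ has norm at most $(k-1)|m|\le\sqrt{|m|}$. The remainder is constant on blocks, so its rank is at most $n/k+1$.
\end{proof}

By \eqref{eq:diag} and Lemma \ref{le:pert}, \emph{we may and do assume that $Y$ has zero diagonal.}

\begin{lemma}\label{le:unique}
If (iii) holds, then the rate function has a unique zero $\mu$. Moreover $\E L_Y\to\mu$, and $L_Y\to\mu$ in probability.
\end{lemma}

\begin{proof}
Changing $(Y_{ij})_{j>i}$ for one value of $i$ is a perturbation of rank at most $2$. By Azuma's inequality and (M), $\P(\rho(L_Y,\E L_Y)>\delta)\le Ce^{-n/C}$ with $C=C(\delta)$. A good rate function has a zero $\mu$, and the lower bound of the LDP gives $\P(\rho(L_Y,\mu)<\delta)\ge e^{-o(n)}$. Hence $\rho(\E L_Y,\mu)\le2\delta$ for large $n$. All claims follow.
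\end{proof}

\subsection{Small entries and free convolution}

We recall, see \cite{Biane,AGZ}, that $q\mapsto q\boxplus\SC_s$ is continuous and that
\begin{equation}\label{eq:sub}
g_{q\boxplus\SC_s}(z)=g_q\big(z+s\,g_{q\boxplus\SC_s}(z)\big).
\end{equation}
Realizing $\SC_s$ as the law of $\sqrt s$ times a fixed semicircular element, the resolvent identity gives $\rho(q\boxplus\SC_s,q\boxplus\SC_{s'})\le|\sqrt s-\sqrt{s'}|$. The next lemma is a variant of the uniform asymptotic freeness of \cite{BC14}.

\begin{lemma}\label{le:free}
For all $s_0,\delta>0$ there is $c>0$ such that the following holds for $\eps\le c$ and $n\ge1/c$. Let $B$ be a deterministic Hermitian matrix. Let $Z$ be Hermitian with zero diagonal and iid centered entries above it, with $|Z_{12}|\le\eps$ and $s=n\E|Z_{12}|^2\le s_0$. Then
$$
\P\big(\rho(L_{B+Z},L_B\boxplus\SC_s)>\delta\big)\le c^{-1}e^{-cn/\eps^2}.
$$
\end{lemma}

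\begin{proof}
Let $z=\ii t$ with $t^2\ge\max(1,2s_0)$, and set $G=(B+Z-z)^{-1}$ and $g=\E\tr G$. The real and imaginary parts of $x\mapsto(x-z)^{-1}$ are differences of convex Lipschitz functions. If $f$ is convex and $1$-Lipschitz, then $\tr f(B+Z)$ is a convex and $\sqrt{2/n}$-Lipschitz function of $(Z_{jk})_{j<k}$. As in \cite{GZ}, Talagrand's inequality gives
\begin{equation}\label{eq:tal}
\P(|\tr G-g|>u)\le Ce^{-nu^2/(C\eps^2)}.
\end{equation}

Set $R=(B-z-sg)^{-1}$, so that $\|R\|\le1$ and $G-R=-R(Z+sg)G$. Fix $j\ne k$, and let $G^0$ be the resolvent obtained by setting $Z_{jk}=Z_{kj}=0$. It is independent of $Z_{jk}$, and
$$
(GR)_{kj}=(G^0R)_{kj}-G^0_{kk}Z_{kj}(G^0R)_{jj}-G^0_{kj}Z_{jk}(G^0R)_{kj}+O(|Z_{jk}|^2).
$$
Since $\|G-G^0\|\le\eps$, we obtain
$$
\E[Z_{jk}(GR)_{kj}]=-\frac sn\E[G_{kk}(GR)_{jj}]-\E[Z_{jk}^2]\,\E[G_{kj}(GR)_{kj}]+O(\eps/n).
$$
We sum over $j\neq k$ and use $\sum_{j,k}|G_{kj}(GR)_{kj}|\le n$. This gives
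$$\E\tr(ZGR)=-s\,\E[\tr G\,\tr(GR)]+O(\eps+1/n).$$
Together with \eqref{eq:tal}, it shows that $g=g_{L_B}(z+sg)+O(\eps+1/n)$, uniformly in $B$. The function $g_{L_B}$ is $t^{-2}$-Lipschitz on $\{\Im z\ge t\}$ and $st^{-2}\le1/2$. Comparing with \eqref{eq:sub}, we get $g=g_{L_B\boxplus\SC_s}(z)+O(\eps+1/n)$. We conclude with \eqref{eq:tal} and (M).
\end{proof}

\section{Large deviations at speed $n$}\label{sec:ldp}

\subsection{Matrices with finite intensity}

We first show that the phases of the entries play no role, and that weak convergence of the intensities is enough.

\begin{lemma}\label{le:finite}
Let $B$ be Hermitian with zero diagonal and iid entries above it. Assume that the restriction of $n\P(|B_{12}|\in\cdot)$ to $(0,\infty)$ converges weakly to a finite measure $\Lambda$. Then $L_B$ satisfies the LDP with speed $n$ and rate function $J_\Lambda$.
\end{lemma}

\begin{proof}
Let $d$ be the mass of $\Lambda$ and let $\bar B=(|B_{ij}|)$. The non-zero entries of $B$ form an Erd\H os--R\'enyi graph with parameter $p_n$, where $np_n\to d$.

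For $D\ge1$, let $V_1$ be the set of vertices which have degree larger than $D$, or which are incident to an entry of modulus larger than $D$. Then $|V_1|/2$ is at most the number of edges divided by $D$, plus the number of edges with $|B_{ij}|>D$. Both numbers are binomial, so Chernoff's bound shows that $|V_1|/n$ is negligible as $D\to\infty$.

For $k\ge3$, let $V_2$ be the union of a maximal family of vertex-disjoint cycles of length at most $k$. Counting such families gives
$$\P(|V_2|\ge km)\le\frac1{m!}\Big(\sum_{j=3}^k(np_n)^j\Big)^m.$$
Hence $|V_2|/n$ is negligible for each fixed $k$.

Set to zero the rows and columns of $B$ and $\bar B$ indexed by $V_1\cup V_2$. The two resulting matrices have norm at most $D^2$. In their graph, a closed walk of length at most $k$ spans a tree, so it crosses each edge equally often in both directions. Their ESDs therefore have the same first $k$ moments. By polynomial approximation, these ESDs are at distance at most $1/D$ if $k=k(D)$ is large. With \eqref{eq:rank}, this shows that $\rho(L_B,L_{\bar B})$ is negligible.

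Finally, by Skorokhod's representation, $\bar B$ and $B^\Lambda$ can be coupled independently entry by entry so that $\E N(\bar B-B^\Lambda)\to0$. Lemma \ref{le:pert} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}: existence of the LDP}

Assume (i). Let $\tilde Y$ be the Hermitian matrix with zero diagonal and $\tilde Y_{ij}=Y_{ij}-m_n$ for $i<j$. Since $m_n\to0$, Lemma \ref{le:pert}(c) allows us to replace $Y$ by $\tilde Y$.

\paragraph{Exponential tightness}
By \eqref{eq:theta} and dominated convergence, $\limsup_n\E N(\tilde Y/K)$ tends to $0$ as $K\to\infty$. Hence $\rho(L_{\tilde Y/K},\delta_0)$ is negligible by Lemma \ref{le:pert}. Since
$$\rho(p,\delta_0)\ge\int\frac{x^2}{1+x^2}\,p(dx)\ge\frac12\,p(|x|\ge1),$$
the mass $L_{\tilde Y}(|x|>K)$ is negligible too. Given $a>0$, we can thus choose $K_j$ such that $\P(L_{\tilde Y}(|x|>K_j)>1/j)\le e^{-n(a+j)}$ for all $n,j\ge1$. The set of $p$ such that $p(|x|>K_j)\le1/j$ for all $j$ is compact. This proves exponential tightness.

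\paragraph{Decomposition of the matrix}
Fix $\eps<1/2$ which is not an atom of $\Lambda$, and set $B_{ij}=\tilde Y_{ij}\one_{|\tilde Y_{ij}|>\eps}$. For $i<j$, set $Z_{ij}=\tilde Y_{ij}$ if $B_{ij}=0$. Otherwise, let $Z_{ij}$ be an independent sample of $\tilde Y_{12}$ conditioned on $|\tilde Y_{12}|\le\eps$. The Hermitian matrix $Z$ is then independent of $B$, and
$$
\tilde Y=B+(Z-\E Z)+\Delta,\qquad\Delta_{ij}=\E Z_{ij}-Z_{ij}\one_{B_{ij}\ne0}.
$$
For fixed $\eps$, \eqref{eq:theta} shows that $\P(B_{12}\ne0)$ and $\E|Z_{12}|^2$ are $O(1/n)$. We also have $\E[\tilde Y_{12}\one_{|Y_{12}|\le1}]=m_n\P(|Y_{12}|>1)$. For large $n$, the left-hand side differs from $\E[\tilde Y_{12}\one_{|\tilde Y_{12}|\le\eps}]$ by at most $2\P(B_{12}\ne0)$. Hence $\E Z_{12}=O(1/n)$ and $\E N(\Delta)=O(1/n)$, so that $N(\Delta)$ is negligible.

The entries of $Z-\E Z$ are bounded by $2\eps$. Moreover $n\operatorname{Var}(Z_{12})\to\theta([0,\eps])$, which decreases to $\sigma^2$ as $\eps\to0$. Applying Lemma \ref{le:free} conditionally on $B$, we find that
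$$
\rho(L_{\tilde Y},L_B\boxplus\SC_{\sigma^2})\quad\text{is negligible as }\eps\to0.
$$

\paragraph{Conclusion}
By Lemma \ref{le:finite} and the contraction principle, $L_B\boxplus\SC_{\sigma^2}$ satisfies an LDP with rate function
$$J^\eps(p)=\inf\{J_{\Lambda_\eps}(q):q\boxplus\SC_{\sigma^2}=p\}.$$
Hence $L_Y$ satisfies an LDP with the good rate function \eqref{eq:gamma}, which depends only on $(\sigma,\Lambda)$. This proves (i)$\Rightarrow$(iii). Lemma \ref{le:unique} gives (iii)$\Rightarrow$(ii) and the uniqueness of the minimizer. \qed

\subsection{Proof of Theorem \ref{th:rate}: the rate function}\label{subsec:rate}

Claim (a) is \eqref{eq:gamma} for $\sigma=0$.

Given $(\sigma,\Lambda)$, let $\eps_n\to0$ so slowly that $\Lambda_{\eps_n}$ has mass $o(n)$. Let $Y^0$ be $B^{\Lambda_{\eps_n}}$ with independent uniform signs on its entries. Let $Z$ be an independent symmetric matrix with zero diagonal and entries $\pm\sigma/\sqrt n$ with uniform signs. Then $Y^0$ has characteristics $(0,\Lambda)$. The function $1-e^{-sx^2}$ has a bounded second derivative and $\P(Y^0_{12}\ne0)\to0$. It follows that $n\E[1-e^{-s(Y^0_{12}+Z_{12})^2}]\to\psi(s)$, so $Y^0+Z$ has characteristics $(\sigma,\Lambda)$. Thus every pair occurs. Since $Y^0+Z$ has the same law as its opposite, $\mu_{\sigma,\Lambda}$ is symmetric.

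By Lemma \ref{le:free}, $\rho(L_{Y^0+Z},L_{Y^0}\boxplus\SC_{\sigma^2})$ is negligible. The map $q\mapsto q\boxplus\SC_{\sigma^2}$ is injective by \eqref{eq:sub}. The contraction principle now gives (b).

If $\Lambda=0$, then $J_{0,\Lambda}$ is finite only at $\delta_0$, and (c) follows from (b). Otherwise, choose $\eps$ which is not an atom, with $d=\Lambda((\eps,\infty))>0$. With probability $e^{-nd/2+o(n)}$, all entries of $Y^0+Z$ have modulus at most $\eps$. Conditionally on this event, they are iid and symmetric, with characteristics $(\sigma,\Lambda-\Lambda_\eps)$. The upper bound of the LDP gives $J_{\sigma,\Lambda}(\mu_{\sigma,\Lambda-\Lambda_\eps})\le d/2$. This measure differs from $\mu_{\sigma,\Lambda}$ by Theorem \ref{th:inj}, whose proof does not use (c). \qed

\begin{remark}[A conjecture on the entropy]\rm
Consider uniform random graphs with $\sim dn/2$ edges and iid marks of law $\gamma$. In \cite[Section 2.3]{BGM} it is conjectured that the rate $\Sigma_{\gamma,d}(\nu,h)$ of a depth-$h$ neighborhood distribution $\nu$ is infinite unless $\DKL(G|G_\gamma)<\infty$. Here $G$ has law $\nu$, and $G_\gamma$ is obtained by resampling its marks. This fails for $h=2$. Let $\gamma$ be uniform on $\{1,2\}$, and let $\pi(k)\propto k^{-3}$, $k\ge1$, have mean $d$. Let $G$ be the first two generations of the unimodular Galton--Watson tree with degree law $\pi$, with all marks equal to $1$. The unmarked tree has rate $\DKL(\pi|\mathrm{Poi}(d))<\infty$ by \cite{BC15}, and giving the mark $1$ to all edges costs $(d/2)\ln2$. Hence $\Sigma_{\gamma,d}(\nu,2)<\infty$. But $\DKL(G|G_\gamma)$ is $\ln2$ times the mean number of edges of $G$, which is $\sum_kk^2\pi(k)=\infty$.
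\end{remark}

\section{From the limiting spectrum to the law of the entries}\label{sec:converse}

\subsection{A fixed point equation}

Equations of the following type are classical for sparse and L\'evy matrices \cite{BoLe,BCC}. In the version stated in \cite{Jung}, $\sigma^2$ multiplies an independent copy of $h$. Here it multiplies the mean of $h$, and we derive the equation directly.

\begin{lemma}\label{le:rde}
For all $(\sigma,\Lambda)$ and $t>0$, there is a random variable $S\in[0,\infty)$ such that, with $h=1/(t+S)$,
$$
\E e^{-sS}=e^{-\E\psi(sh)}\quad\text{for all }s\ge0,\qquad g_{\mu_{\sigma,\Lambda}}(\ii t)=\ii\,\E h.
$$
\end{lemma}

\begin{proof}
Assume first that $\sigma=0$ and that $\Lambda$ is finite. Write $\ii h$ for the diagonal entry, at the root, of the resolvent at $\ii t$ of the weighted Galton--Watson tree. It satisfies $\Re h>0$, and $h$ is real because the tree is bipartite. Schur's formula gives $1/h=t+\sum_kx_k^2h_k$. Here $(x_k)$ is a Poisson process of intensity $\Lambda$, and the $h_k$ are independent copies of $h$. The claim is then the formula for the Laplace functional of a Poisson process.

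In general, set $\Lambda^k=\Lambda_{1/k}+k^2\sigma^2\delta_{1/k}$. The corresponding exponents $\psi_k$ converge to $\psi$ locally uniformly. We claim that $\mu_{0,\Lambda^k}\to\mu_{\sigma,\Lambda}$. Let $Y^k$ be $B^{\Lambda^k}$ with independent uniform signs. Let $k(n)\to\infty$ take all large integer values. If it grows slowly enough, then $Y^{k(n)}$ has characteristics $(\sigma,\Lambda)$ and $\rho(\E L_{Y^{k(n)}},\mu_{0,\Lambda^{k(n)}})\to0$. The claim follows from Lemma \ref{le:unique}.

Along a subsequence, the variables $h^k\in[0,1/t]$ associated with $\Lambda^k$ converge in law to some $h$. Then $\E e^{-sS^k}\to e^{-\E\psi(sh)}$, which tends to $1$ as $s\to0$. So $S^k$ converges in law to a finite variable $S$, and both identities pass to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{th:inj}}

To a pair $(\sigma,\Lambda)$ we associate the function
\begin{equation}\label{eq:phi}
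\varphi(w)=\int_0^\infty we^{-sw}\psi(s)\,ds=\frac{\sigma^2}w+\int\frac{x^2}{w+x^2}\,\Lambda(dx),\qquad w>0.
\end{equation}
It is non-increasing, tends to $0$ at infinity, and determines $(\sigma,\Lambda)$. Take two pairs, indexed by $0$ and $1$, with the same limit $\mu_{\sigma,\Lambda}$. Set
$$
f=\varphi_1-\varphi_0,\qquad M(w)=\sup_{w'\ge w}|f(w')|.
$$
We shall show that an average of $f$ near $t^2$ is $o(M(t^2))$, and that this forces $f=0$.

\paragraph{Interpolation}
Fix $t\ge1$ such that $\varphi_0(t^2)\le1/2$. Let $S_j,h_j$ be given by Lemma \ref{le:rde} for $j=0,1$, and set $\Psi_j(s)=\E\psi_j(sh_j)$. These are Bernstein functions vanishing at $0$. For $u\in[0,1]$, there is thus a variable $S_u\ge0$ with Laplace transform $\exp(-(1-u)\Psi_0-u\Psi_1)$. For $a\ge0$, set
$$
D(a)=\E\frac1{t+a+S_1}-\E\frac1{t+a+S_0},\qquad\|D\|=\sup_{a\ge0}\,(t+a)|D(a)|\le1.
$$
Our assumption gives $D(0)=0$. We differentiate $\E(t+a+S_u)^{-1}=\int_0^\infty e^{-s(t+a)}\E e^{-sS_u}ds$ in $u$, which is allowed since $\psi_j(s)\le C(1+s)$. With $U$ uniform on $[0,1]$ and $c=t+a+S_U$, we get
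$$
D(a)=-\E\int_0^\infty e^{-sc}(\Psi_1-\Psi_0)(s)\,ds.
$$
By \eqref{eq:phi}, for a fixed $c\ge t$ we have $\int_0^\infty ce^{-sc}\Psi_j(s)ds=\E\varphi_j(c/h_j)$. Taking $h_1$ independent of $c$, we obtain
\begin{equation}\label{eq:D}
D(a)=-\E\Big[\frac{f(c/h_1)+r(c)}c\Big],
\end{equation}
where, for a fixed $c\ge t$,
$$
r(c)=\E\varphi_0(c/h_1)-\E\varphi_0(c/h_0)=\frac{\sigma_0^2}cD(0)+\int\frac{x^2}c\,D\Big(\frac{x^2}c\Big)\Lambda_0(dx).
$$
The last expression gives $|r(c)|\le\|D\|\varphi_0(ct)\le\|D\|\varphi_0(t^2)$. Since $c\ge t+a$ and $c/h_1\ge t^2$, \eqref{eq:D} yields $\|D\|\le M(t^2)+\|D\|/2$. Hence $\|D\|\le2M(t^2)$. We insert this bound in \eqref{eq:D} at $a=0$ and find
\begin{equation}\label{eq:key}
\Big|\E\Big[\frac t{t+S_U}\,f(t^2+\zeta_t)\Big]\Big|\le2\varphi_0(t^2)M(t^2),\qquad\zeta_t=(t+S_U)(t+S_1)-t^2\ge0.
\end{equation}

\paragraph{Conclusion}
Since $th_j\le1$, we have $\E e^{-stS_u}\ge e^{-\psi_0(s)-\psi_1(s)}$. So the variables $tS_u$ are tight, uniformly in $t$ and $u$. Hence $\zeta_t$ is tight, and $t/(t+S_U)\to1$ in probability as $t\to\infty$.

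Suppose that $f\ne0$. Lemma \ref{le:analytic} below provides $w_k\to\infty$ such that $|f(w_k)|=M(w_k)>0$ and $f(w_k+\cdot)/f(w_k)\to1$ locally uniformly. Take $t^2=w_k$ in \eqref{eq:key} and divide by $M(w_k)$. The left-hand side tends to $1$ by bounded convergence, whereas the right-hand side tends to $0$. This is a contradiction. \qed

\subsection{Proofs of (ii)$\Rightarrow$(i) and of Corollary \ref{cor:main}}

\begin{lemma}\label{le:tight}
Let $\xi,\xi'$ be independent with law $\gamma_n$. If $(\E L_Y)_n$ is tight, then
\begin{equation}\label{eq:symm}
\lim_{K\to\infty}\limsup_{n\to\infty}\,n\E\big[1\wedge|\xi-\xi'|^2/K^2\big]=0.
\end{equation}
If \eqref{eq:symm} holds and $\xi\to0$ in probability, then $(\theta_n)$ is bounded and tight.
\end{lemma}

\begin{proof}
For the first claim, it suffices to show that $n\E[1\wedge|\xi-\xi'|^2/K_n^2]\to0$ for every sequence $K_n\to\infty$. Set $G=(Y/K_n-\ii)^{-1}$. By tightness, $\E\Im\tr G\to1$, so there is $i=i_n$ such that $\E\Im G_{ii}\to1$. Let $G'$ be the resolvent of $Y/K_n$ with row and column $i$ removed, and let $y\in\C^{n-1}$ be the removed column. Schur's formula and the identity $\Im\langle y,G'y\rangle=\|G'y\|^2$ give $\Im G_{ii}\le(1+\|G'y\|^2)^{-1}$. Hence $\|G'y\|\to0$ in probability. The same holds for $\|G'(y-y')\|$, where $y'$ is an independent copy of $y$.

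The coordinates of $y-y'$ are independent and symmetric, and they are independent of $G'$. For uniform signs and vectors $v_j$ in a Hilbert space, the Paley--Zygmund inequality gives $\P(\|\sum\pm v_j\|^2\ge\frac12\sum\|v_j\|^2)\ge1/12$. Therefore
$$
\sum_j|y_j-y_j'|^2\,\|G'e_j\|^2\to0\quad\text{in probability}.
$$
The numbers $\|G'e_j\|^2=\Im G'_{jj}$ are at most $1$, and their average tends to $1$ in probability by interlacing. With probability tending to $1$, at least $n/2$ of them exceed $1/2$. So a sum of $\lceil n/2\rceil$ independent copies of $|\xi-\xi'|^2/K_n^2$ tends to $0$ in probability. Taking Laplace transforms proves the first claim.

For the second claim, \eqref{eq:symm} implies that $n\E[1\wedge|\xi-\xi'|^2]=O(1)$. For large $n$ and all $K\ge1/2$, we have $\P(|\xi|>2K)\le2\P(|\xi-\xi'|>K)$. Hence $n\P(|\xi|>1)=O(1)$ and $\lim_K\limsup_n\theta_n([K,\infty))=0$. Finally, set $\bar\xi=\xi\one_{|\xi|\le1}$ and define $\bar\xi'$ likewise. Then
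$$
2\E|\bar\xi-m_n|^2=\E|\bar\xi-\bar\xi'|^2\le4\E[1\wedge|\xi-\xi'|^2]+2\P(|\xi|>1)=O(1/n),
$$
which bounds the mass of $\theta_n$.
\end{proof}

\paragraph{End of the proof of Theorem \ref{th:main}}
Assume (ii), with limit $\mu$. By Lemma \ref{le:tight}, $(\theta_n)$ is relatively compact. Suppose that it converges along a subsequence to the measure associated with $(\sigma,\Lambda)$. At the other dimensions, use the model of Section \ref{subsec:rate} with these characteristics. The implication (i)$\Rightarrow$(ii) then gives $\mu=\mu_{\sigma,\Lambda}$. By Theorem \ref{th:inj}, all limit points of $(\theta_n)$ coincide. This is (i). \qed

\paragraph{Proof of Corollary \ref{cor:main}}
Lemma \ref{le:unique} gives (iii)$\Rightarrow$(ii). Assume (ii), with limit $\mu$. By \eqref{eq:symm}, $\xi-\xi'\to0$ in probability. Let $c_n$ be a median of $\Re\xi$. Since $0$ is a median of $\Im\xi$, we get $\xi-c_n\to0$ in probability. Let $\hat Y$ have zero diagonal and entries $Y_{ij}-c_n$ elsewhere. Then $Y-(\hat Y-c_n\mathrm{Id})$ has rank at most one.

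Property \eqref{eq:symm} is invariant under shifts, so the second part of Lemma \ref{le:tight} applies to $\hat Y$. Every subsequence thus has a further subsequence along which $L_{\hat Y}$ converges to a symmetric measure. Along it, $-c_n$ must converge to a center of symmetry of $\mu$. A probability measure has at most one such center, so $c_n$ converges to some $c$. Hence $L_{\hat Y}$ converges, and it satisfies (iii) by Theorem \ref{th:main}. Since $\rho(L_Y,L_{\hat Y-c\,\mathrm{Id}})\le|c_n-c|+\pi/n$, so does $L_Y$. \qed

\section{Sparse matrices with diverging average degree}\label{sec:sparse}

In this section $Y$ is given by \eqref{eq:sparse} and the speed is $nd$. Set $\zeta_{ij}=A_{ij}|X_{ij}|^2$. Let $W_n$ be the kernel equal to $n|Y_{ij}|^2=(n/d)\zeta_{ij}$ on the cell $(i,j)$ of the $n\times n$ grid for $i\ne j$. On the diagonal cells we give it the value $\ell'(0)$, at which $\ell^*$ vanishes.

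We follow the plan of \cite{Aug}: we prove an LDP for $\upsilon_{W_n}$, and we compare $L_Y$ with $\upsilon_{W_n}$. To reach all $d\to\infty$, we arrange that every union bound involves only $e^{O(n)}$ events.

\subsection{Continuity of the spectral measure of a kernel}

Let $\|W\|_\square=\sup|\iint W(x,y)f_1(x)f_2(y)\,dx\,dy|$, the supremum being over $0\le f_1,f_2\le1$. For a finite partition $\cQ$ of $[0,1]$, let $W_\cQ$ be obtained by averaging $W$ over products of classes. We identify partitions of $[n]$ with partitions of $[0,1]$ into unions of cells.

\begin{lemma}\label{le:kernel}
\begin{itemize}
\item[(a)] $\rho(\upsilon_W,\upsilon_{W'})\le2\|W-W'\|_\square^{1/2}$.
\item[(b)] For all $C,\delta>0$ there is $k$ with the following property. If $W$ is constant on the cells of the $n\times n$ grid and $\|W\|_1\le C$, then $\rho(\upsilon_W,\upsilon_{W_\cQ})\le\delta$ for some partition $\cQ$ of $[n]$ into at most $k$ classes.
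\item[(c)] The level sets of $I_\gamma$ are compact.
\end{itemize}
\end{lemma}

\begin{proof}
Assume first that the kernels have bounded marginals. We use a functional from \cite{AEK}. For $t\ge1$ and $f>0$ with $\ln f$ bounded, set
$$
F_W(t,f)=\int(tf-\ln f)+\frac12\iint W(x,y)f(x)f(y)\,dx\,dy.
$$
From $e^u\ge1+u$ and \eqref{eq:qve}, for every bounded function $u$,
$$
F_W(t,h_te^u)-F_W(t,h_t)\ge\int u\,(th_t-1+h_t\,Wh_t)=0.
$$
So $F_W(t):=\inf_fF_W(t,f)$ is attained at $h_t$, and $0<h_t\le1$. It follows that $|F_W(t)-F_{W'}(t)|\le\frac12\|W-W'\|_\square$. The function $F_W$ is concave in $t$, with supergradient $\int h_t=-\ii g_{\upsilon_W}(\ii t)$. This supergradient is $1$-Lipschitz on $[1,\infty)$, so it is the derivative. Hence, for $s>0$,
\begin{equation}\label{eq:FtoG}
|g_{\upsilon_W}(\ii t)-g_{\upsilon_{W'}}(\ii t)|\le s+\frac2s\max_{r\in\{t,t+s\}}|F_W(r)-F_{W'}(r)|.
\end{equation}
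The choice $s=\|W-W'\|_\square^{1/2}$ gives (a). Since $\upsilon_W$ has second moment $\|W\|_1$, the map $W\mapsto\upsilon_W$ and the bound (a) extend to all kernels by density.

For (b), let $s\le1$ and $T=(1+s\mathbb Z)\cap[1,3]$. For $t\in T$, let $\tilde h_t$ be $h_t$ rounded up to a multiple of $s^2$. Let $\cQ$ be the partition generated by these functions. Its number of classes is bounded in terms of $s$. We have $F_W(t,f)=F_{W_\cQ}(t,f)$ if $f$ is constant on classes, and the solution of \eqref{eq:qve} for $W_\cQ$ is such a function. Hence, for $t\in T$,
$$
F_W(t)\le F_{W_\cQ}(t)\le F_W(t,\tilde h_t)\le F_W(t)+(3+2C)s^2.
$$
By \eqref{eq:FtoG}, $\rho(\upsilon_W,\upsilon_{W_\cQ})\le(9+4C)s$. This proves (b).

Since $\ell$ is finite, $\ell^*$ is superlinear, so the level sets of $\cH$ are uniformly integrable. By \cite[Theorem C.7]{BCCZ}, a uniformly integrable sequence of kernels has a subsequence which converges for $\|\cdot\|_\square$ after measure-preserving relabelings. Relabelings change neither $\cH(W)$ nor $\upsilon_W$. Moreover $\cH(W)=\sup_\cQ\cH(W_\cQ)$ by Jensen's inequality and martingale convergence, so $\cH$ is lower semicontinuous for $\|\cdot\|_\square$. Together with (a), this proves (c).
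\end{proof}

\subsection{Large deviations for the empirical kernel}

\begin{proposition}\label{pr:kernel}
$\upsilon_{W_n}$ satisfies the LDP with speed $nd$ and rate function $I_\gamma$.
\end{proposition}

\begin{proof}
\emph{Upper bound.} Let $T$ be a sum of $m$ of the variables $\zeta_{ij}$, $i<j$, and set $v=md/n$. Then $\E e^{\lambda T}\le e^{v\ell(\lambda)}$ for all real $\lambda$. By Chernoff's bound, $\Xi=v\,\ell^*(T/v)$ satisfies $\P(\Xi\ge s)\le2e^{-s}$. Hence $\E e^{(1-\eps)\Xi}\le2/\eps$ for $0<\eps<1$.

Let $\cQ$ be a partition of $[n]$ into at most $k$ classes. Then $nd\,\cH((W_n)_\cQ)$ is bounded by a sum of at most $k^2$ independent variables of this type, one for each unordered pair of classes. For a pair of equal classes, this uses the convexity of $\ell^*$ and our choice on the diagonal cells. Therefore
$$
\P\big(\cH((W_n)_\cQ)>a\text{ for some such }\cQ\big)\le k^n(2/\eps)^{k^2}e^{-(1-\eps)a\,nd}.
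$$
Outside this event, the trivial partition gives $\|W_n\|_1\le C(a)$. If $k=k(a,\delta)$ is chosen as in Lemma \ref{le:kernel}(b), then $\upsilon_{W_n}$ is within distance $\delta$ of $\{I_\gamma\le a\}$. Since $d\to\infty$ and this set is compact, the upper bound follows for all closed sets.

\emph{Lower bound.} Let $\cH(W)<\infty$. By Lemma \ref{le:kernel}(a), it suffices to prove that for all $\delta>0$,
\begin{equation}\label{eq:lower}
\P(\|W_n-W\|_\square\le\delta)\ge e^{-nd(\cH(W)+o(1))}.
\end{equation}
Averaging $W$ over dyadic squares, and mixing it with the constant $\ell'(0)$, do not increase $\cH$. We may thus assume that $W$ is a positive dyadic step function. The map $\ell':\R\to(0,\infty)$ is a bijection. Define $\lambda_{ij}$ by $\ell'(\lambda_{ij})=W(i/n,j/n)$, and let $\P'$ have density proportional to $\exp(\sum_{i<j}\lambda_{ij}\zeta_{ij})$. Since $d/n\to0$, a direct computation gives
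$$
\|\E'W_n-W\|_1\to0,\qquad\DKL(\P'|\P)=nd\,(\cH(W)+o(1)).
$$
Also $\ln\E'e^{u(\zeta_{ij}-\E'\zeta_{ij})}\le Cu^2d/n$ for $|u|\le1$. The cut norm of $W_n-\E'W_n$ is attained on one of $4^n$ pairs of subsets of $[n]$. Chernoff's bound therefore gives $\P'(\|W_n-\E'W_n\|_\square>\delta/2)\le2\cdot4^ne^{-c\,nd}\to0$. Now \eqref{eq:lower} follows from the entropy inequality $\ln\P(\mathcal E)\ge-(\DKL(\P'|\P)+\ln2)/\P'(\mathcal E)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:sparse}}

In view of Proposition \ref{pr:kernel}, it remains to show that $\rho(L_Y,\upsilon_{W_n})$ is negligible.

\paragraph{Truncation}
Let $R\ge1$, and let $\hat Y$ be obtained from $Y$ by setting to zero the entries with $|X_{ij}|>R$. Let $V$ be the set of vertices of degree at most $Rd$ in $A$. Let $Y'$ be $\hat Y$ with the rows and columns outside $V$ set to zero, and let $W'$ be the kernel with values $n|Y'_{ij}|^2$.

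For $\lambda>0$ and a fixed set $J\subset[n]$, Chernoff's bound gives
\begin{align*}
\P\Big(\sum_{i<j}\zeta_{ij}\one_{|X_{ij}|>R}>\delta nd\Big)&\le\exp\Big(-\lambda\delta nd+nd\int_{|x|>R}e^{\lambda|x|^2}\gamma(dx)\Big),\\
\P\Big(\sum_{i<j,\ \{i,j\}\cap J\ne\emptyset}\zeta_{ij}>\delta nd\Big)&\le\exp\big(-\lambda\delta nd+|J|d\,\ell(\lambda)\big).
\end{align*}
If $|V^c|>n/\sqrt R$, then $A$ has more than $\sqrt R\,nd/2$ edges. This has probability at most $e^{nd(2-\sqrt R)/2}$. A union bound over the sets $J$ with $|J|\le n/\sqrt R$ shows that $\tr(Y-Y')^2$ is negligible as $R\to\infty$. Moreover $\|W_n-W'\|_1=\tr(Y-Y')^2+\ell'(0)/n$.

By \eqref{eq:rank}, Lemma \ref{le:kernel}(a) and (M), it is now enough to fix $R$ and $z=\ii t$ with $t\ge2R^{3/2}$, and to prove that
\begin{equation}\label{eq:goal}
|g_{L_{Y'}}(z)-g_{\upsilon_{W'}}(z)|\quad\text{is negligible}.
\end{equation}
Below, $C$ denotes constants which depend only on $R$. Every column of $Y'$ has squared norm at most $R^3$.

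\paragraph{Sparse quadratic forms}
Let $y$ be a vector with independent coordinates such that $|y_j|\le R/\sqrt d$ and $\P(y_j\ne0)\le d/n$. Let $\mathcal A$ be the event that $y$ has at most $Rd$ non-zero coordinates. For a deterministic matrix $H$ with $\|H\|\le1$, set $Q=\sum_{j\ne k}\bar y_jH_{jk}y_k$. We claim that
\begin{equation}\label{eq:chaos}
\P(\mathcal A,\ |Q|>\delta)\le e^{-\omega_nd},
\end{equation}
where $\omega_n\to\infty$ may depend on $R$ and $\delta$, but not on $H$.

For a set of indices $J$, write $y^J$ for the restriction of $y$ to $J$, and set $Q_J=\langle y^J,Hy^{J^c}\rangle$. Then $Q$ is $4$ times the average of $Q_J$ over all $J$, and $|Q_J|\le R^3$ on $\mathcal A$. So on $\mathcal A\cap\{|Q|>\delta\}$, a proportion at least $\delta/(8R^3)$ of the sets $J$ satisfy $|Q_J|>\delta/8$. By Markov's inequality, it suffices to bound $\P(\mathcal A,|Q_J|>\delta/8)$ for a fixed $J$.

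We condition on $y^{J^c}$, and we may assume that $v=Hy^{J^c}$ satisfies $\|v\|^2\le R^3$. Choose $\tau>0$ such that $R^2\tau+R^{5/2}\sqrt\tau\le\delta/8$. The set $J'=\{j\in J:|v_j|>\tau/\sqrt d\}$ has at most $R^3d/\tau^2$ elements. On $\mathcal A$, the indices outside $J'$ contribute at most $R^2\tau$ to $|Q_J|$. If $y$ has $m$ non-zero coordinates in $J'$, these contribute at most $R^{5/2}\sqrt{m/d}$. Hence $|Q_J|>\delta/8$ forces $m>\tau d$. For large $n$, this has probability at most $(eR^3\tau^{-3}d/n)^{\tau d}$. Since $d/n\to0$, the claim follows.

\paragraph{A good event}
For $K\subset[n]$, let $G^K$ be the resolvent at $z$ of the submatrix of $\hat Y$ indexed by $K$, extended by zeros. For $i\notin K$, set
$$
Q_i(K)=\sum_{j\ne k}\hat Y_{ij}G^K_{jk}\hat Y_{ki}.
$$
Given the submatrix, the vectors $(\hat Y_{ki})_{k\in K}$, $i\notin K$, are independent. Call $i\notin K$ \emph{bad for $K$} if its vector has at most $Rd$ non-zero coordinates and $|Q_i(K)|>\delta$. Let $\mathcal E$ be the event that, for every $K$, at most $\delta n$ indices are bad for $K$. By \eqref{eq:chaos},
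$$\P(\mathcal E^c)\le4^ne^{-\delta\omega_nnd}.$$
For $i\in V\setminus K$ we have $|Q_i(K)|\le2R^3$. Hence, on $\mathcal E$,
\begin{equation}\label{eq:good}
\sum_{i\in V\setminus K}|Q_i(K)|\le C\delta n\qquad\text{for all }K\subset V.
\end{equation}

\paragraph{Random thinning}
We now fix a matrix in $\mathcal E$, with $\delta<1$. We deduce from \eqref{eq:good} a bound on $Q_i(V\setminus i)$ by averaging over $K$.

Let $U\subset V$, and let $K$ be obtained by deleting each element of $U$ independently with probability $\eps$. Write $\mathbf E$ for the expectation over $K$. Let $H$ be the submatrix of $\hat Y$ indexed by $U$, and let $P$ be the coordinate projection on $U\setminus K$. For $v\in\C^U$ and $u=G^Uv$, multiplying $(H-z)u=v$ by $G^K$ gives
$$
G^Kv-G^Uv=G^KHPu-Pu.
$$
We have $\mathbf E\|Pu\|^2=\eps\|u\|^2$ and
$$\mathbf E\|HPu\|^2=\eps^2\|Hu\|^2+\eps(1-\eps)\sum_j|u_j|^2\|He_j\|^2.$$
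Since $\|u\|\le\|v\|$, $\|Hu\|\le\|v\|$ and $\|He_j\|^2\le R^3$, we obtain
\begin{equation}\label{eq:thin}
\mathbf E\|(G^K-G^U)v\|^2\le C\eps\|v\|^2.
\end{equation}

Take $i\in V$ and $U=V\setminus i$. With $y=(\hat Y_{ki})_{k\in U}$, we have $Q_i(K)=\langle y,G^Ky\rangle-\sum_j|y_j|^2G^K_{jj}$. Applying \eqref{eq:thin} to $y$ and to the basis vectors gives $\mathbf E|Q_i(K)-Q_i(V\setminus i)|\le C\sqrt\eps$.

Now let $K$ be a thinning of $V$ itself. Given $i\notin K$, it is a thinning of $V\setminus i$. Hence, by \eqref{eq:good},
$$
\eps\sum_{i\in V}|Q_i(V\setminus i)|\le\mathbf E\sum_{i\in V\setminus K}|Q_i(K)|+C\eps^{3/2}n\le C(\delta+\eps^{3/2})n.
$$
The choice $\eps=\delta^{2/3}$ yields $\sum_{i\in V}|Q_i(V\setminus i)|\le C\delta^{1/3}n$.

\paragraph{Conclusion}
Let $G=G^V$ and $i\in V$. We use Schur's formula and the identity $G^{V\setminus i}_{jj}=G_{jj}-G_{ji}G_{ij}/G_{ii}$. They give
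$$
-\frac1{G_{ii}}=z+\sum_j|Y'_{ij}|^2G_{jj}+r_i,\qquad r_i=Q_i(V\setminus i)-\sum_j|Y'_{ij}|^2\,\frac{G_{ji}G_{ij}}{G_{ii}}.
$$
Since $\sum_j|G_{ij}|^2=\sum_j|G_{ji}|^2=\Im G_{ii}/t$, the last sum has modulus at most $R^2/d$.

Let $b_i/\ii$ be the value on the $i$-th cell of the solution of \eqref{eq:qve} for $W'$. The $b_i$ solve the same system as the $G_{ii}$, with $r_i=0$. Both are bounded by $1/t$, so subtracting the two systems gives
$$
\sum_{i\in V}|G_{ii}-b_i|\le\frac{R^3}{t^2}\sum_{i\in V}|G_{ii}-b_i|+\frac1{t^2}\sum_{i\in V}|r_i|,
$$
where $R^3/t^2\le1/4$. For $i\notin V$, both $b_i$ and the diagonal entry of $(Y'-z)^{-1}$ equal $-1/z$. Therefore, on $\mathcal E$,
$$|g_{L_{Y'}}(z)-g_{\upsilon_{W'}}(z)|\le C(\delta^{1/3}+1/d).$$
Since $\delta$ is arbitrary and $\frac1{nd}\ln\P(\mathcal E^c)\to-\infty$, this proves \eqref{eq:goal} and the theorem. \qed

\section{Differences of Stieltjes functions}\label{sec:analytic}

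The difference of two functions of the form \eqref{eq:phi} may oscillate, and it may decay faster than any power. The next lemma shows that it is nevertheless almost constant near some of the points where it dominates its tail.

\begin{lemma}\label{le:analytic}
Let $\varphi_0\ne\varphi_1$ be of the form \eqref{eq:phi}. Set $f=\varphi_1-\varphi_0$ and $M(w)=\sup_{w'\ge w}|f(w')|$. There is a sequence $w_k\to\infty$ such that $|f(w_k)|=M(w_k)>0$ and $f(w_k+\zeta)/f(w_k)\to1$ locally uniformly in $\zeta\in\C$.
\end{lemma}

\begin{proof}
The functions $\varphi_j$ extend holomorphically to $\C\setminus(-\infty,0]$. They satisfy $\Im\varphi_j(w)\le0$ for $\Im w>0$, and $|\varphi_j(w)|\le\varphi_j(1)$ for $\Re w\ge1$. On the upper half-plane, set
$$
F=\frac1{\varphi_0-\ii}-\frac1{\varphi_1-\ii}=\frac f{(\varphi_0-\ii)(\varphi_1-\ii)}.
$$
Then $|F|\le\min(2,|f|)$, and $|f|\le C|F|$ when $\Re w\ge1$. Since $F$ is bounded and holomorphic, its boundary values satisfy the Poisson inequality \cite[Chapter II]{Gar}:
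\begin{equation}\label{eq:poisson}
\ln|F(a+\ii b)|\le\E\ln|F(a+b\Gamma)|,\qquad a\in\R,\ b>0,
\end{equation}
where $\Gamma$ is a standard Cauchy variable. As $F\not\equiv0$, this implies $\int(1+x^2)^{-1}\ln|F(x)|\,dx>-\infty$.

For $x\ge16$, set $\eta(x)=1/(\ln x\,\ln\ln x)$. This function decreases, $x\eta(x)$ increases, and $\int_{16}^\infty x^{-1}\eta(x)\,dx=\infty$. The function $M$ is continuous and positive, and it tends to $0$. Since $|F|\le M$ on $(0,\infty)$, the finiteness of the logarithmic integral shows that $M(x)e^{x\eta(x)}$ is unbounded. Hence there are $w=w_k\to\infty$ such that
\begin{equation}\label{eq:record}
M(x)e^{x\eta(x)}\le M(w)e^{w\eta(w)}\qquad\text{for }16\le x\le w.
\end{equation}
We move $w$ to the right, to a point where the supremum $M(w)$ is attained. Since $M$ is constant in between, \eqref{eq:record} still holds, and now $|f(w)|=M(w)$.

For $16\le x\le w$, \eqref{eq:record} gives $\ln M(x)\le\ln M(w)+\eta(w)(w-x)$. For $x\ge w$, we have $M(x)\le M(w)$. For $x<16$, we use $|F(x)|\le2\le CM(16)$. Altogether, for almost every real $x$,
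$$
\ln|F(x)|\le C+\ln M(w)+\eta(w)\min(|x-w|,w),
$$
with $C$ independent of $k$. Let $R\ge1$, and let $|\zeta|\le R$ with $\Im\zeta>0$. Since $\E\min(|\Gamma|,w)\le1+\ln w$, \eqref{eq:poisson} yields
$$
\ln|F(w+\zeta)|\le C+\ln M(w)+R\,\eta(w)(2+\ln w).
$$
The last term tends to $0$ as $k\to\infty$. By continuity and the symmetry $f(\bar w)=\overline{f(w)}$, we get
$$
\limsup_{k\to\infty}\,\sup_{|\zeta|\le R}\Big|\frac{f(w_k+\zeta)}{f(w_k)}\Big|\le C',
$$
where $C'$ does not depend on $R$. By Montel's theorem these functions form a normal family, and every limit point is a bounded entire function equal to $1$ at $0$. Liouville's theorem concludes the proof.
\end{proof}

\end{document}
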